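# Diophantine tuples beyond the larger sieve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_k(n)$ be the largest size of a set of positive integers in which $ab+n$ is a $k$-th power for all distinct $a,b$. We prove that $M_2(n)$ is bounded by an absolute constant for almost all $n$. For all $n$ we prove $M_k(n)\ll\log|n|/\log\log|n|$, and we obtain the same saving in the Erdős–Moser problem on sets whose pairwise sums are squares. We also bound $M_2(n)$ almost linearly in the number of prime factors of $n$, solve the boundedness problem for bipartite Diophantine tuples, and give a polylogarithmic bound for shifted product sets in the perfect powers. All results are unconditional.

## 1. Introduction

Let $k\ge2$ and $n\ne0$ be integers. A set of positive integers is a *$D_k(n)$-tuple* if $ab+n$ is a $k$-th power for all distinct elements $a,b$. The central conjecture in the subject is that $M_2(n)$ is bounded independently of $n$. Its additive counterpart is the problem of Erdős and Moser: how large can a set be if all sums of two distinct elements are squares?

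### Previous results

* **General $n$.** Dujella [D2] proved $M_2(n)\ll\log|n|$, and the record is Yip's $(2+o(1))\log|n|$ [Y2]. For every $k$ the best known order is $\log|n|$ [Y1, CY]. For the Erdős–Moser problem in $[1,N]$ it is $\log N$, due to Rivat, Sárközy and Stewart [RSS]; see Gyarmati [G] for two sets. These bounds come from Gallagher's larger sieve.
* **Special $n$.** Dujella and Luca [DL] bounded $M_2(\pm p)$ absolutely for primes $p$. They also bounded $M_2(n)$ in terms of the number $\omega(n)$ of distinct prime factors when $n$ is squarefree, and showed $M_2(n)\ll\log\log|n|$ for almost all $n$. Recently Dujella [D3] proved $M_2(\pm p^r)\ll r$.
* **Bipartite tuples.** If $ab+n$ is a square for all $a\in A$ and $b\in B$, is $\min(|A|,|B|)$ bounded in terms of $n$? This has been open even for $n=\pm1$ [BuG, CY, TY].
* **Perfect powers.** Let $\tilde f(x)$ be the largest size of a set of integers in $[1,x]$ for which, for some $0<|n|\le x$, every $ab+n$ with $a\neq b$ is a perfect power. Croot and Yip [CY] proved $\tilde f(x)\le\exp(O((\log\log x)^2))$. They obtained $O((\log x)^4)$ under the Lander–Parkin–Selfridge conjecture, and $O((\log x/\log\log x)^2)$ under that and the uniformity conjecture together.

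### New results

**Theorem 1.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that the integers $0<|n|\le X$ with $M_2(n)>C_\varepsilon$ lie in $O_\varepsilon(X^\varepsilon)$ classes of $\mathbb Q^*/\mathbb Q^{*2}$. In particular there are $O_\varepsilon(X^{1/2+\varepsilon})$ of them, and $O_\varepsilon(X^\varepsilon)$ are squarefree.*

Since $M_2(ng^2)\ge M_2(n)$, replacing $X^{1/2+\varepsilon}$ by $o(X^{1/2})$ would prove the full conjecture.

**Theorem 2.** *Let $k\ge2$ and $N\ge3$. Let $n$ and the elements of $A$ and $B$ be nonzero rationals with numerators and denominators at most $N$ in absolute value. Suppose that $a+b$ is a $k$-th power for all $(a,b)\in A\times B$, or that $ab+n$ is a $k$-th power for all $(a,b)\in A\times B$. Then*
$$\min(|A|,|B|)\ll\frac{\log N}{\log\log N},$$
*with an absolute constant. If $k$ is composite, then $\min(|A|,|B|)\ll_k\sqrt{\log N}$.*

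*Consequently, for integers $|n|\ge3$, we have $M_k(n)\ll\log|n|/\log\log|n|$ uniformly in $k$, and $M_k(n)\ll_k\sqrt{\log|n|}$ for composite $k$.*

**Theorem 3.** *Let $n\neq0$ be an integer and $s=\omega(n)+2$. If $A,B$ are sets of nonzero integers and $ab+n$ is a square for all $(a,b)\in A\times B$, then*
$$\min(|A|,|B|)\ll s(\log s)^2 .$$

This solves the bipartite problem for every $n$. It also gives $M_2(n)\ll s(\log s)^2$, so $M_2(\pm p^r)$ is absolutely bounded.

**Theorem 4.** *Let $k,N,n$ be as in Theorem 2. Let $A,B$ be any sets of at most $m$ nonzero rationals satisfying the same size restriction. Then $ab+n$ is a $k$-th power for only $O(m^{3/2}\sqrt{\log N})$ pairs $(a,b)\in A\times B$, uniformly in $k$. The same holds for $a+b$. Consequently*
$$\tilde f(x)\ll(\log x)^3/(\log\log x)^2 .$$

I do not prove that $M_2(n)$ is bounded for all $n$. A bound for each fixed $k$ follows from the Bombieri–Lang conjecture by [CHM]. The preprint [S] reports that on 7 December 2026 Alpöge announced a proof, with a colleague, of Vojta's conjecture and hence of Bombieri–Lang. I have not seen that proof and do not use it. If confirmed, it would supersede the orders of magnitude in Theorems 1–3 for fixed $k$. Bombieri–Lang by itself gives neither effective constants nor uniformity in $k$, whereas the constants in Theorems 2–4 are effective.

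### Method

The larger sieve sees only the residues of $a$ and $b$. We also use the residues of the roots $\sqrt{ab+n}$, whose signs are unknown. The product formula and a positivity argument give one inequality despite the signs (§2). For squares, we bound the top eigenvalue of a matrix built from the signs (§4). We then bound it from below by a trace argument in the style of Alon and Boppana (§5). Theorem 3 adds a Thue–Siegel argument. Theorem 1 iterates the determinant method, as in Ellenberg, Lawrence and Venkatesh [ELV].

We quote two facts about large elements.

* **(L1)** A $D_2(n)$-tuple has at most 21 elements $\ge|n|^3$ [D1].
* **(L2)** A $D_k(n)$-tuple has $O(1)$ elements $\ge2|n|^{17}$, uniformly in $k$ [CY, Corollary 4.5].

**Notation.** The letter $v$ denotes a place of $\mathbb Q$, with $|p|_p=1/p$. The height of $x\ne0$ is $h(x)=\sum_v\log^+|x|_v=h(1/x)$, and $h(0)=0$. Always $L\ge3$. There are $e^{O(L)}$ rationals of height at most $L$. We write $V(\cdot)$ for a Vandermonde determinant, and $c,C$ for positive absolute constants that may change from line to line.

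## 2. The cycle inequality

A *$k$-graph* consists of finite sets $A,B\subset\mathbb Q$, a set of edges in $A\times B$, and nonzero rationals $u_a,u'_b,x_{ab}$ such that
$$a-b=u_au'_b\,x_{ab}^k\qquad\text{for every edge }(a,b).$$
Its *height* is the maximum of $h$ on $A\cup B$. It is a *$k$-grid of size $m$* if $|A|=|B|=m$ and all pairs are edges. These notions are symmetric in $A$ and $B$. Rational Möbius maps with no pole in $A\cup B$ take grids to grids. For $k=2$ the signs of the $x_{ab}$ may be chosen freely.

The substitutions $b\mapsto-b$ and $b\mapsto-n/b$ turn the pairs for which $a+b$, respectively $ab+n$, is a nonzero $k$-th power into a $k$-graph. Any two $m$-element sets of reals have subsets of size $\lfloor m/2\rfloor$ lying in disjoint intervals, as one sees by comparing medians. Passing to these subsets removes zero values. A $D_k(n)$-tuple can be split into two halves. So, by (L2), Theorem 2 follows from:

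**Theorem 2′.** *A $k$-grid of size $m$ and height at most $L$ has $m\ll L/\log L$. If $k$ is composite, then $m\ll_k\sqrt L$.*

A *cycle* is an ordered quadruple $(a,a',b,b')$ with $a\ne a'$, $b\neq b'$ and all four edges present. Put
$$\mu=\frac{x_{ab}x_{a'b'}}{x_{ab'}x_{a'b}},\qquad \lambda=\mu^k=\frac{(a-b)(a'-b')}{(a-b')(a'-b)},\qquad \lambda-1=\frac{(a-a')(b-b')}{(a-b')(a'-b)}\ne0 .$$
The numerator of $\mu-1$ is familiar from the gap principles in [G, DL]. Define
$$d_v=\log^+\frac1{|\lambda-1|_v},\qquad T_v=\log\left|\frac{\mu^k-1}{(\mu-1)^k}\right|_v .$$
Then $\sum_vd_v=h(\lambda-1)$ and $\sum_vT_v=0$. Let $\Pi$ be the number of ordered two-edge paths, of the form $(a,b,a')$ or $(b,a,b')$.

**Proposition 5.** *Let $k$ be prime, and take a $k$-graph of height at most $L$. If $k$ is odd, assume that $\lambda>0$ on every cycle. Then for every set $S$ of places,*
$$\sum_{\text{cycles}}\ \sum_{v\in S}T_v\le CkL\,\Pi .$$

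*Proof.* Since $\sum_vT_v=0$, it suffices to find $E_v\ge0$ with $\sum_{\text{cycles}}T_v\ge-E_v$ and $\sum_vE_v\ll kL\Pi$.

*Primes $p\ne k$.* If $d_p=0$, then $T_p=0$. If $d_p>0$, then $\mu$ reduces to a simple root of $X^k-1$ modulo $p$. In both cases
$$T_p=d_p\,\big(k\cdot\mathbf 1_{\mu\equiv1\ (p)}-1\big).\tag{1}$$

For fractions $x=x_1/x_2$ and $y=y_1/y_2$ in lowest terms, put $[x,y]=|x_1y_2-x_2y_1|$. For distinct vertices, $\log[x,y]\le3L$. For each $\ell\ge1$, the condition $p^\ell\mid[x,y]$ is an equivalence relation on $\mathbb Q$. Call its classes *discs*. Any two discs for the same $p$ are nested or disjoint.

We have $|\lambda-1|=[a,a'][b,b']/([a,b'][a',b])$. So a disc contributes $+1$ to $\operatorname{ord}_p(\lambda-1)$ if it meets the cycle in exactly $\{a,a'\}$ or $\{b,b'\}$. It contributes $-1$ if it meets the cycle in exactly $\{a,b'\}$ or $\{a',b\}$, and $0$ otherwise. Discs of opposite signs would overlap without being nested, so they cannot both occur. Hence $d_p/\log p$ is the number of discs contributing $+1$.

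Fix $a\ne a'$ and a disc containing both. Let $W$ be the set of their common neighbours outside the disc, and put $\xi_b=x_{ab}/x_{a'b}$. For $b,b'\in W$, the ratio $\mu=\xi_b/\xi_{b'}$ is a $k$-th root of unity modulo $p$. So the relation $\mu\equiv1$ splits $W$ into at most $k$ classes. By Cauchy–Schwarz,
$$\sum_{b\ne b'\in W}(k\cdot\mathbf 1_{\mu\equiv1}-1)\ge-k|W| .$$
The discs containing $a$ and $a'$, over all $p$ and with weight $\log p$, have total weight $\log[a,a']\le3L$. The same argument applies to pairs $b,b'$. This gives suitable $E_p$ with sum at most $3kL\Pi$.

*The places $k$ and $\infty$, for odd $k$.* Since $\mu>0$, we have $T_\infty\ge0$. If $\mu\equiv1\pmod k$, then $\operatorname{ord}_k(\mu^k-1)=\operatorname{ord}_k(\mu-1)+1$, so $T_k\ge0$. Otherwise $T_k=0$.

*The places $2$ and $\infty$, for $k=2$.* Fix $a\ne a'$, and now let $W$ be the set of all their common neighbours. Cauchy's determinant formula gives
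$$-\sum_{b\neq b'\in W}T_v=\log\prod_{b\ne b'}\left|\frac{\xi_b-\xi_{b'}}{\xi_b+\xi_{b'}}\right|_v=\log\left|\det\Big(\frac{2\xi_b}{\xi_b+\xi_{b'}}\Big)_{b,b'\in W}\right|_v .$$
The entries have height $O(L)$, and $\log|W|\ll L$. So the right side is at most $CL|W|$. Summing over $a,a'$ completes the proof. ∎

For a grid of size $m\ge2$, write $\mathbb E$ for the average over cycles. Proposition 5 becomes
$$\mathbb E\sum_{v\in S}T_v\le CkL/m.\tag{2}$$
For $k=2$ this implies
$$\mathbb E(d_2+d_\infty)\ll L/m.\tag{3}$$
Indeed, taking all $x_{ab}>0$ gives $T_\infty=\log\big((\mu+1)^2/|\lambda-1|\big)\ge d_\infty$. For the place $2$, choose the signs so that the odd part of each $x_{ab}$ is $1$ modulo $4$. If $\mu$ is a 2-adic unit, then $T_2=d_2-2\log2\ge d_2/3$. Otherwise $T_2=d_2=0$.

## 3. Theorem 4, and Theorem 2′ for $k\ge3$

*Proof of Theorem 4.* We may assume that $k$ is prime. At most $m$ pairs give the value zero. It therefore suffices to show that a $k$-graph of height at most $L$ with $|A\cup B|\le m$ has $O(m^{3/2}L^{1/2})$ edges. We may take $m$ to be a power of $2$.

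Choose a real $z\notin A\cup B$ with at most $m/2$ points on each side. Split the edges crossing $z$ into two graphs, according to whether $|a-z|\ge|b-z|$. In the first graph $(a-b)/(a-z)\in[1,2]$, and in the second $(a-b)/(z-b)\in[1,2]$. In either graph every cycle has $\lambda\in[1/4,4]$.

Now $T_\infty$ is invariant under $\mu\mapsto1/\mu$. For $\mu<1$ it is at least $-(k-1)\log(1-\mu)\ge(k-1)/4$. So by Proposition 5 each graph has $Q\ll L\Pi$ cycles. If it has $e$ edges, Cauchy–Schwarz gives
$$\Pi^2\le2m^2(2Q+\Pi),\qquad e^2\le m(\Pi+e).$$
Hence $\Pi\ll Lm^2$ and $e\ll m^{3/2}L^{1/2}$. Repeat the argument on each side of $z$. The total number of edges is $\ll\sum_{i\ge0}2^i(m/2^i)^{3/2}L^{1/2}\ll m^{3/2}L^{1/2}$.

Finally, every positive perfect power up to $2x^2$ is a $k$-th power for a prime $k\le\log_2(2x^2)$. So $m=\tilde f(x)$ satisfies
$$m(m-1)\ll\frac{\log x}{\log\log x}\,m^{3/2}\sqrt{\log x},$$
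which gives the stated bound. ∎

**Lemma 6.** *In a $k$-grid of size $m\geq2$, the proportion of cycles with $d_p>0$ is at least $c/p-C/m$. If $\gcd(k,p-1)>1$, it is at least $c/\sqrt p-C/m$.*

*Proof.* If a ball in $\mathbb Q_p$ contains one of the pairs $\{a,a'\}$, $\{b,b'\}$ and misses the other, then $d_p>0$. Take a smallest ball containing more than half of $A$ or more than half of $B$. If it contains at most half of the other set, we are done.

Otherwise, make the ball $\mathbb Z_p$ by an affine change of variable. Let $\alpha_t,\beta_t$ count the elements of $A,B$ in $t+p\mathbb Z_p$. By minimality, these counts are at most $m/2$. Put $R=\sum_t(\alpha_t^2+\beta_t^2)$. The required proportion is then at least $cR/m^2-C/m$, and $R\ge m^2/(2p)$ by Cauchy–Schwarz.

If $\gcd(k,p-1)>1$, take a nontrivial character $\chi$ modulo $p$ with $\chi^k=1$. Extend it to $\mathbb Q^*$ by $\chi(p)=1$. Put $\alpha'_t=\sum_{a\equiv t}\bar\chi(u_a)$ and $\beta'_t=\sum_{b\equiv t}\bar\chi(u'_b)$. Then
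$$m^2/4-R\le\sum_{t\ne t'}\alpha_t\beta_{t'}=\sum_{t\ne t'}\alpha'_t\beta'_{t'}\chi(t-t')\le\sqrt p\,R .$$
The last step holds because the eigenvalues of this circulant form are Gauss sums or zero. So $R\gg m^2/\sqrt p$. ∎

*Proof of Theorem 2′ for $k\ge3$.* We may assume that $m$ is large. After halving $m$, we may assume that $A$ and $B$ lie in disjoint intervals, so that $\lambda>0$.

Suppose that $k$ is an odd prime. Let $S$ be the set of primes $p\le\sqrt m$ with $p\not\equiv0,1\pmod k$. For these primes, (1) gives $T_p=(k-1)d_p$. Moreover $\sum_{p\in S}(\log p)/p\gg\log m$, uniformly in $k$. For large $k$ this holds because, by Brun–Titchmarsh, the omitted primes contribute $O(1+(\log m)/k)$. For the remaining $k$ it is Mertens' theorem in progressions. Now (2) and Lemma 6 give $m\log m\ll L$, so $m\ll L/\log L$.

The case $k=2$ is proved in §5. The uniform bound for all $k$ then follows by passing to a prime divisor of $k$.

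Suppose that $k$ is composite. We may assume $k=qq'$ with primes $q\ge q'$. There is a reduced class modulo $k$ whose primes $p$ have $\gcd(k,p-1)=q'$. If $q>q'$, take $p\equiv1\ (q')$ and $p\equiv-1\ (q)$. If $q=q'$, take $p\equiv1+q\ (q^2)$.

Regard the grid as a $q$-grid with roots $x_{ab}^{q'}$. Modulo these primes, $y^k\equiv1$ implies $y^{q'}\equiv1$, so $T_p=(q-1)d_p$. Let $S$ consist of these primes up to a small constant times $m^2$. By (2), the second part of Lemma 6 and the prime number theorem in progressions,
$$L/m\gg\sum_{p\in S}\frac{\log p}{\sqrt p}\gg_km.\qquad∎$$

## 4. A spectral inequality

Let $f(z)=f_0\prod_{i=1}^4(z-a_i)$, with $f_0,a_i\in\mathbb Q$, and suppose that $f$ is not a constant times a square. Let $b_1,\dots,b_m$ be distinct rationals with $f(b_j)=y_j^2$, where $y_j\in\mathbb Q^*$. For odd $p$ and $j\ne j'$ put
$$\rho_{jp}=\min_i|b_j-a_i|_p,\qquad e_p(j,j')=\log^+\frac{\rho_{jp}}{|b_j-b_{j'}|_p}.$$
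If $e_p(j,j')>0$, then $\rho_{jp}=\rho_{j'p}$, and $y_j/y_{j'}$ is congruent modulo $p$ to a sign $\sigma_p(j,j')=\pm1$. Otherwise put $\sigma_p(j,j')=0$. Define a real symmetric matrix $G$ by
$$G_{jj'}=\sum_{p>2}\sigma_p(j,j')\,e_p(j,j'),\qquad G_{jj}=0 .$$

**Proposition 7.** *If all $a_i$ and $b_j$ have height at most $L$, then every eigenvalue of $G$ is at most $20L$.*

This is an explicit form of the positivity of the Néron–Tate pairing, which also underlies Mumford's gap principle. We prove it directly with an interpolation determinant.

*Proof.* Replacing $y_j$ by $-y_j$ changes the sign of row and column $j$. So it suffices to prove
$$\sum_{j,j'} n_jn_{j'}G_{jj'}\le20L\sum_j n_j^2$$
for positive integers $n_j$. We multiply all $n_j$ by an even integer tending to infinity, and put $N=\sum n_j$. In this proof, error terms may depend on all the fixed data. Put
$$y_j(z)=y_j\prod_i\Big(1+\frac{z-b_j}{b_j-a_i}\Big)^{1/2}\in\mathbb Q[[z-b_j]].$$

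*Step 1: a nonzero determinant.* Let $J=\bigoplus_j\mathbb Q[z]/(z-b_j)^{n_j}$, and let $y\in J$ have components $y_j(z)$. Let $W_D\subset J$ consist of the elements $P+Qy$, where $P,Q$ are polynomials of degree less than $D$.

If $P+Qy=0$ in $J$, then $P^2-fQ^2$ has at least $N$ zeros, counted with multiplicity. For $D=N/2-2$ this forces $P=Q=0$, so $W_{N/2-2}$ has codimension $4$. If $W_{D+1}=W_D$, then $W_D$ contains $1$ and is stable under multiplication by $z$, so $W_D=J$. Hence $W_{N/2+2}=J$.

We can therefore choose a basis $\phi_1,\dots,\phi_N$ of $J$ among the $z^e,z^ey$ with $e<N/2+2$, including all those with $e<N/2-2$. Let $\Delta\in\mathbb Q^*$ be the determinant of their Taylor coefficients of order less than $n_j$ at the points $b_j$.

For each $j$ introduce a set $\mathbf w_j$ of $n_j$ variables, said to be of type $j$. Let $\mathbf w$ be the union of these sets. Put $F=\det(\phi_i(w))_{i,\,w\in\mathbf w}$, using the branch $y_j$ for variables of type $j$. Then $F/\prod_jV(\mathbf w_j)$ is a power series. Its value is $\pm\Delta$ at the *centre*, where each variable of type $j$ equals $b_j$.

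*Step 2: a bound for $F$.* Fix a place $v$. Suppose that the variables take bounded values in $\mathbb C_v$, that the $y_j(w)$ are bounded, and that all mutual distances are $\gg1/N$. We claim that
$$\log|F|_v\le\tfrac12\log|V(\mathbf w)|_v+O(N\log N).\tag{4}$$

Expand $F$ along the functions that involve $y$. There are at most $2^N$ terms, indexed by partitions $\mathbf w=\mathbf s\cup\mathbf s'$ into parts of size $N/2+O(1)$. Each term is $\pm V(\mathbf s)V(\mathbf s')\prod_{w\in\mathbf s'}y(w)$ times two Schur polynomials of bounded degree. These polynomials have size at most $N^{O(1)}$.

Deleting $O(1)$ variables changes each $\log|V|_v$ by $O(N\log N)$, so we may assume that $|\mathbf s|=|\mathbf s'|$. Cauchy's formula then gives
$$V(\mathbf s)^2V(\mathbf s')^2=\pm V(\mathbf s\cup\mathbf s')\det\Big(\frac1{w-w'}\Big)_{w\in\mathbf s,\,w'\in\mathbf s'} .$$
The last determinant has size at most $e^{O(N\log N)}$, which proves (4).

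*Step 3: local bounds for $\Delta$.* For $v\in\{2,\infty\}$ put $\rho_{jv}=e^{-4L}$ and $\sigma_v=e_v=0$. At these two places the closed discs of radius $\rho_{jv}$ about the $b_j$ are disjoint, and $y_j(z)$ converges on the $j$-th disc. We claim that, for every $v$,
$$\log|\Delta|_v\le\frac12\sum_{j<j'}n_jn_{j'}\big(\log|b_j-b_{j'}|_v-\sigma_v(j,j')e_v(j,j')\big)-\frac14\sum_jn_j^2\log\rho_{jv}+o(N^2).\tag{5}$$

Let $v=\infty$ and $\rho=e^{-4L}$. Give the variables of type $j$ the values $b_j+\tau\zeta$, where $\zeta^{n_j}=1$. By the maximum principle, $|\Delta|\le|F|/\prod_j|V(\mathbf w_j)|$ for some $\tau$ with $|\tau|=\rho$. We have $\log|V(\mathbf w_j)|=\frac12n_j^2\log\rho+o(N^2)$. By Riemann sums and the mean value property, the sum of $\log|w-w'|$ over $\mathbf w_j\times\mathbf w_{j'}$ is $n_jn_{j'}\log|b_j-b_{j'}|+o(N^2)$. Now (4) gives (5).

Let $v=p$. Fix $\kappa\in p^{\mathbb Q}$ with $1/p<\kappa<1$. Let the variables of type $j$ range over the disc $|w-b_j|_p\le\kappa\rho_{jp}$ in $\mathbb C_p$, on which $y_j(z)$ converges. If $e_p(j,j')=0$, the discs for $j$ and $j'$ are disjoint. Otherwise they coincide, and $y_j(z)=\sigma_p(j,j')y_{j'}(z)$ on this disc.

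Hence $F$ is divisible by $w-w'$ whenever $w,w'$ have the same type, or have types with $\sigma_p=1$. Let $\Psi$ be the quotient of $F$ by all these factors. It is analytic on the closed polydisc, and
$$|\Delta|_p=|\Psi(\text{centre})|_p\prod_{j<j',\ \sigma_p=1}|b_j-b_{j'}|_p^{n_jn_{j'}} .$$

After rescaling to the unit polydisc, $|\Psi|_p$ attains its maximum at every point whose reduction avoids a certain hypersurface. So it attains its maximum at a point where any two variables in a common disc are at distance exactly $\kappa\rho_{jp}$. Apply (4) at that point. Up to $O(\log(1/\kappa))$, a pair of variables of types $j,j'$ contributes the following to the resulting bound for $\log|\Delta|_p$:

* $-\frac12\log\rho_{jp}$, if $j=j'$;
* $\log|b_j-b_{j'}|_p-\frac12\log\rho_{jp}$, if $\sigma_p=1$;
* $\frac12\log\rho_{jp}$, if $\sigma_p=-1$;
* $\frac12\log|b_j-b_{j'}|_p$, if $\sigma_p=0$.

Each of the last three equals $\frac12(\log|b_j-b_{j'}|_p-\sigma_pe_p)$. Since $\kappa$ can be arbitrarily close to $1$, we obtain (5).

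*Step 4: the product formula.* Outside a finite set of places independent of $N$, all entries of the determinant are integral and all main terms in (5) vanish. There (5) holds with no error term. Summing over $v$ gives
$$\sum_{j,j'}n_jn_{j'}G_{jj'}\le\sum_jn_j^2\sum_v\log\frac1{\rho_{jv}}+o(N^2).$$
Finally, $\sum_v\log(1/\rho_{jv})\le8L+\sum_ih(b_j-a_i)\le20L$. ∎

## 5. Theorem 2′ for squares

**Proposition 8.** *Suppose that a 2-grid has size $m$ and height at most $L$, and that at least half of its cycles have $h(\lambda-1)\ge L/100$. Then $m\ll L/\log L$.*

*Proof.* We may assume that $m$ is large. Then (3) gives $\mathbb E\sum_{p>2}d_p\gg L$.

For odd $p$ and $\ell\ge1$, put $s_{p,\ell}=\pm1$ if $\mu\equiv\pm1\pmod{p^\ell}$, and $s_{p,\ell}=0$ otherwise. Then $d_p=\sum_\ell|s_{p,\ell}|\log p$. The numerator of $\lambda-1$ divides $[a,a'][b,b']$, so
$$\sum_{p>2}d_p\le\sum_{p^\ell\mid[a,a']}|s_{p,\ell}|\log p+\sum_{p^\ell\mid[b,b']}|s_{p,\ell}|\log p .$$
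Here and in the rest of the proof, $p$ is odd. After interchanging $A$ and $B$ if necessary, the second sum has average $\gg L$. Fix an $a'$ for which this remains true.

For $a\in A'=A\setminus\{a'\}$, write $s_{p,\ell}(a;b,b')$ for the value of $s_{p,\ell}$ on the cycle $(a,a',b,b')$. Let $\delta_{p,\ell}(b,b')$ be the proportion of $a\in A'$ for which it is nonzero. Thus $\mathbb E_{b,b'}\sum_{p^\ell\mid[b,b']}\delta_{p,\ell}\log p\gg L$. Since $\log[b,b']\le3L$, Hölder's inequality gives
$$\mathbb E_{b,b'}\sum_{p^\ell\mid[b,b']}\delta_{p,\ell}^{\,4}\log p\gg L.\tag{6}$$

Choose $a_1,\dots,a_4\in A'$ independently and uniformly at random. Define a random symmetric matrix, indexed by $B$ and with zero diagonal, by
$$G_{bb'}=\sum_{p,\ell}\log p\ \prod_{i=1}^4s_{p,\ell}(a_i;b,b').$$
Its entries are $O(L)$, because $h(\lambda-1)\ll L$.

*The eigenvalues.* Put $\tilde z=1/(z-a')$. Then $\tilde b-\tilde a=c_a(x_{ab}/x_{a'b})^2$, with $c_a$ independent of $b$. Also $\lambda-1=(\tilde b-\tilde b')/(\tilde b'-\tilde a)$. So $G$ is the matrix of §4 for
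$$f(z)=\prod_i\frac{z-\tilde a_i}{c_{a_i}},\qquad\text{the points }\tilde b,\qquad y_b=\prod_i\frac{x_{a_ib}}{x_{a'b}}.$$
By Proposition 7 its eigenvalues are at most $\Lambda=60L$, unless the $a_i$ form two equal pairs. That exceptional event has probability $O(m^{-2})$.

For $x\le\Lambda$ we have $x^3+\Lambda x^2-\Lambda^2x-\Lambda^3=(x-\Lambda)(x+\Lambda)^2\le0$. Since $\operatorname{tr}G=0$, it follows that $\operatorname{tr}G^3+\Lambda\operatorname{tr}G^2\le m\Lambda^3$ outside the exceptional event. On that event the left side is $O(m^3L^3)$. Therefore
$$\mathbb E\operatorname{tr}G^3+\Lambda\,\mathbb E\operatorname{tr}G^2\le CmL^3.\tag{7}$$

*The moments.* Expand either trace. By independence, the expectation of each term is a positive weight times the fourth power of an average over $a\in A'$. So every term has nonnegative expectation, whatever the signs are. In particular $\mathbb E\operatorname{tr}G^3\ge0$.

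In $\mathbb E\,G_{bb'}^2$, keep only the terms in which the two primes are equal. The average of $s_{p,\ell}s_{p,\ell'}$ over $a$ is $\delta_{p,\max(\ell,\ell')}\ge\delta_{p,\ell}\delta_{p,\ell'}$. The integer $[b,b']$ has $O(L/\log L)$ distinct prime factors. So Cauchy–Schwarz gives
$$\mathbb E\,G_{bb'}^2\ge\sum_p\Big(\sum_\ell\delta_{p,\ell}^{\,4}\log p\Big)^2\gg\frac{\log L}L\Big(\sum_{p^\ell\mid[b,b']}\delta_{p,\ell}^{\,4}\log p\Big)^2 .$$
By (6), $\mathbb E\operatorname{tr}G^2\gg m^2L\log L$. Now (7) gives $m^2L^2\log L\ll mL^3$. ∎

*Proof of Theorem 2′ for $k=2$.* Let $m(L)$ be the largest size of a 2-grid of height at most $L$. Take such a grid, of size $m\ge2$. Call a cycle *small* if $h(\lambda-1)<L/100$. By Proposition 8, we need only treat the case where more than half of the cycles are small.

Discard each small cycle whose triple $(a,a',b')$ occurs in fewer than $(m-1)/5$ small cycles, or whose triple $(a',b,b')$ does. This discards at most $2/5$ of all cycles, so some small cycle $(a_1,a',b_1,b')$ remains.

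Apply the Möbius map sending $a',b',a_1$ to $\infty,0,1$. In the new coordinate, the cycle $(a,a',b,b')$ has $\lambda-1=-b/a$. So at least $(m-1)/5$ elements $b$, including $b_1$, have $h(b)<L/100$. Also at least $(m-1)/5$ elements $a\neq a'$ have $h(b_1/a)<L/100$. These elements contain a grid of size at least $m/10$ and height at most $L/50$.

We have shown that, for $L\ge150$,
$$m(L)\le\max\{CL/\log L,\ 10\,m(L/50)\}.$$
Induction gives $m(L)\ll L/\log L$. This completes the proof of Theorems 2′ and 2. ∎

## 6. Proof of Theorem 3

**Lemma 9.** *Take a 2-grid in $\mathbb Q^*$ of size $j\ge1$ and height at most $L$. If $|b/a|_v\le e^{-\gamma}$ for all $(a,b)\in A\times B$, then $\gamma\le CL/j$.*

*Proof.* The case $j=1$ is trivial, and $j\ll L$ by Theorem 2′. So assume that $j\ge2$ and that $\gamma$ is large.

The binomial series gives $(1-b/a)^{1/2}\in\mathbb Q_v$ within $O(e^{-\gamma})$ of $1$. We have $x_{ab}^2=(a/u_a)(1/u'_b)(1-b/a)$. Fix square roots of all $a/u_a$ and $1/u'_b$ in $\mathbb C_v$. Choose the sign of $x_{ab}$ so that it is the product of the three square roots. Then $|\mu-1|_v\ll e^{-\gamma}$, so $T_v\ge\gamma-O(1)$ on every cycle. Now apply (2) and $j\ll L$. ∎

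We use Roth's lemma in two variables [BG, Lemma 6.3.7].

> Let $P\in\mathbb Q[Z_1,Z_2]$ be nonzero, with partial degrees at most $d_1,d_2$. Let $z\in\mathbb Q^2$ and $0<\sigma\le\frac12$. Suppose that $d_2\le\sigma d_1$ and $\min_jd_jh(z_j)\ge\sigma^{-1}(h(P)+8d_1)$. Then $P$ has a nonzero Taylor coefficient at $z$ of some order $(e_1,e_2)$ with $e_1/d_1+e_2/d_2\le4\sqrt\sigma$.

**Lemma 10.** *For $0<\theta\le\frac12$ there are an integer $r\ll\log(1/\theta)$ and a number $K\le\theta^{-C}$ with the following property. Let $a_1,\dots,a_r\in\mathbb Q^*$ be distinct, of height at most $L$. Let $z_1,z_2\in\mathbb Q^*$ be such that the numbers $(a_i-z_1)(a_i-z_2)$ all lie in one class of $\mathbb Q^*/\mathbb Q^{*2}$. Suppose that $h(z_1)\ge KL$, and that at some place $v$ we have $\log|z_j|_v\le-\theta h(z_j)$ for $j=1,2$. Then $h(z_2)<Kh(z_1)$.*

*Proof.* Let $C_0$ be a large absolute constant. The implied constants in the estimates below do not depend on it. Let $r$ be the least positive even integer with $\tau:=2^{r/2-1}\ge C_0r/\theta$. Put $R=2^{r-1}=2\tau^2$ and $K=2^{C_0r}$.

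Suppose that $h(z_2)\ge Kh(z_1)$. Let $H$ be large in terms of all the data, and put $D_j=\lceil H/h(z_j)\rceil$. Then $D_1L\le2H/K$ and $D_2\le2D_1/K$.

*The auxiliary function.* For each of the $R$ subsets $I\subset\{1,\dots,r\}$ of even size, put
$$Y_I=\prod_{i\in I}(1-Z_1/a_i)^{1/2}(1-Z_2/a_i)^{1/2}\in\mathbb Q[[Z_1,Z_2]].$$
We seek $F=\sum_IP_IY_I$, with $P_I\in\mathbb Z[Z_1,Z_2]$ and $\deg_{Z_j}P_I<D_j$, such that the coefficient of $Z_1^{f_1}Z_2^{f_2}$ in $F$ vanishes whenever $f_1<\tau D_1$ and $f_2<\tau D_2$.

There are twice as many unknowns as equations. Since $4^e\binom{1/2}e\in\mathbb Z$, the equations can be written with integer coefficients of size $e^{O(r\tau D_1L)}$. Siegel's lemma gives a nontrivial solution of size $e^{O(r\tau D_1L)}\le e^H$.

*Nonvanishing.* The $Y_I$ form a basis of a multiquadratic extension of $\mathbb Q(Z_1,Z_2)$. So the norm of $F$, a product of $R$ series $\sum\pm P_IY_I$, is a nonzero polynomial. Its partial degrees are at most $2RD_j$, and its height is $O(Rr\tau D_1L)$. By the choice of $K$, Roth's lemma applies with $d_j=2RD_j$ and $\sigma=(8R)^{-2}$. So the norm has a nonzero Taylor coefficient at $z=(z_1,z_2)$ of order at most $D_j$ in each variable $Z_j$.

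We have $8e^L|z_j|_v\le e^{-\theta h(z_j)/2}$, so the $Y_I$ converge $v$-adically near $z$. As $|I|$ is even, $Y_I(z)^2$ is a nonzero rational square. Hence each $Y_I$ has rational Taylor coefficients at $z$. It follows that $F$ has a Taylor coefficient $g\in\mathbb Q^*$ at $z$, of some order $(e_1,e_2)$ with $e_j\le D_j$.

*The contradiction.* Up to order $(D_1,D_2)$, the Taylor coefficients at $z$ of the $P_I$ and of
$$Y_I=Y_I(z)\prod_{i\in I}\prod_{j=1}^2\Big(1-\frac{Z_j-z_j}{a_i-z_j}\Big)^{1/2}$$
have absolute values and a common denominator at most $e^{O(rH)}$. So $h(g)\ll rH$, and $\log|g|_v\ge-O(rH)$.

On the other hand, the coefficient of $Z_1^{f_1}Z_2^{f_2}$ in $F$ has $v$-adic size at most $e^{O(H)}(4e^L)^{f_1+f_2}$. Also $|z_j|_v^{-e_j}\le e^{O(H)}$. Re-expanding $F$ at $z$ gives
$$|g|_v\le e^{O(H)}\sum_{f_1\ge\tau D_1\text{ or }f_2\ge\tau D_2}\ \prod_{j=1}^2\big(8e^L|z_j|_v\big)^{f_j}\le e^{O(H)-\theta\tau H/2}.$$
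Since $\theta\tau\ge C_0r$, the two bounds contradict each other. ∎

*Proof of Theorem 3.* Let $S$ consist of $\infty$ and the primes dividing $n$. Replace $b$ by $-n/b$, as in §2. It then suffices to bound the size $m$ of a 2-grid in $\mathbb Q^*$ in which
$$h(a/b)=\sum_{v\in S}\ell_v(a,b),\qquad \ell_v(a,b)=\log^+|a/b|_v .$$

We construct subgrids $\Gamma_1\subset\Gamma_2\subset\cdots$, possibly empty, with $h(a/b)\le2^t$ on $\Gamma_t$. For large $t$, let $\Gamma_t$ be the whole grid. Obtain $\Gamma_{t-1}$ from $\Gamma_t$ by deleting a maximal family of disjoint pairs $(a,b)$ with $h(a/b)>2^{t-1}$. Let $m_t$ be the number of pairs deleted, and put $m_1=0$. After division by any one of its elements, $\Gamma_t$ has height at most $2^{t+1}$. In particular $\Gamma_1$ has size $O(1)$.

Call $v\in S$ *active at $t$* if $\ell_v(a,b)\ge2^t/(4s)$ for some pair in $\Gamma_t$. Let $s_t$ be the number of places active at $t$.

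*Few pairs are deleted at each step.* Suppose that $m_t\geq1$, and fix $v$. Order the deleted $a$'s by decreasing $|a|_v$, and the deleted $b$'s by increasing $|b|_v$. Lemma 9, applied to the first $j$ of each, gives $\ell_v(a_j,b_j)\ll2^t/j$. Hence $\ell_v(a_i,b_j)\ll2^t/\min(i,j)$. The sum of $\ell_v$ over the deleted pairs is therefore $O(2^t\log(2m_t))$.

The deleted pairs have total height more than $m_t2^{t-1}$. The inactive places contribute at most $m_t2^{t-2}$ of this. So $m_t\ll s_t\log(2m_t)$, and thus
$$m_t\ll s_t\log s.\tag{8}$$

*Each place is active for few $t$.* Take $r$ and $K$ from Lemma 10 with $\theta=1/(16s)$. We may assume that $m\ge r$. Let $t_0$ be least such that $\Gamma_{t_0}$ has size at least $r$. Divide the whole grid by an element of $\Gamma_{t_0}$, and put $L=2^{t_0+1}$.

If $v$ is active at $t\ge t_0$, then $\Gamma_t$ contains either a $b$ with $\log|b|_v\le-2^t/(8s)$, or an $a$ with $\log|a|_v\ge2^t/(8s)$. In the first case
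$$2^t/(8s)\le h(b)\le2^{t+1},\qquad\log|b|_v\le-\theta h(b).$$
Suppose that the first case occurs at both $t$ and $t'>t$, and that $2^t/(8s)\ge KL$. Apply Lemma 10 to the two corresponding $b$'s and to $r$ elements $a$ of $\Gamma_{t_0}$. It gives $2^{t'}/(8s)<K2^{t+1}$.

So the first case occurs for only $O(\log s)$ values $t\ge t_0$. The second case reduces to the first on applying $z\mapsto1/z$ and interchanging $A$ and $B$. Hence $\sum_{t\ge t_0}s_t\ll s\log s$. By (8),
$$m\le r+O(1)+\sum_{t\ge t_0}m_t\ll s(\log s)^2.\qquad∎$$

## 7. Proof of Theorem 1

Let $m\ge3$. Consider the projective space $\mathbb P^M$ with coordinates $a_i$ ($1\le i\le m$) and $x_{il}$ ($i<l$). Let $Y_m$ be the closed subset on which all the forms $x_{il}^2-a_ia_l$ are equal, and call their common value $\nu$. Let $U\subset Y_m$ be the open set where $\nu\ne0$ and the $a_i$ are distinct and nonzero.

A $D_2(n)$-tuple of size $m$ gives a point of $U(\mathbb Q)$, and this point determines $n$ modulo squares. We first show that $U$ contains no positive-dimensional subvariety of low degree.

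**Lemma 11.** *Let $Z\subset Y_m$ be an irreducible complex subvariety of dimension $j\ge1$ and degree $d$ that meets $U$. Then*
$$d\ge\max\big(2^{\binom j2-1},\ \sqrt m/4\big).$$

*Proof.* The intersection of the affine cone over $Z$ with $\{\nu=1\}$ is an étale double cover of $Z\setminus\{\nu=0\}$. Let $Z'$ be one of its components. It has dimension $j$ and degree at most $2d$, and $x_{il}^2=1+a_ia_l$ on it.

Some $j$ of the $a_i$ are algebraically independent on $Z'$. The $\binom j2$ polynomials $1+a_ia_l$ in these variables are distinct irreducibles. By Kummer theory, the projection of $Z'$ to these $j$ coordinates has degree at least $2^{\binom j2}$. So $2d\ge2^{\binom j2}$.

For the second bound, cut $Z'$ by general hyperplanes. This gives an irreducible curve of degree at most $2d$, on which the $a_i$ are distinct nonzero functions. On its smooth projective model, the poles of all the coordinates are bounded by one effective divisor $D$ of degree at most $2d$.

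Some $a_l$ is nonconstant. If $g$ of the $a_i$ are constant, then the corresponding roots $\sqrt{1+a_ia_l}$ generate an extension of $\mathbb C(a_l)$ of degree $2^g$. So $2^g\le2d$. Each of the other $a_i$ has a pole at one of the at most $2d$ points of $D$.

Suppose that $2u$ of the $a_i$ have a pole at the same point $Q$. Write them as $1/\alpha_1,\dots,1/\alpha_u$ and $1/\beta_1,\dots,1/\beta_u$. In Puiseux series at $Q$, each entry of the $u\times u$ matrix
$$\big(\alpha_i^{-1/2}\beta_l^{-1/2}(1+\alpha_i\beta_l)^{1/2}\big)_{i,l}$$
is one of the coordinates $x$, up to sign. So its determinant $\Delta$ is a rational function whose poles are bounded by $uD$. By the Cauchy–Binet formula,
$$\det\big((1+\alpha_i\beta_l)^{1/2}\big)=V(\alpha)V(\beta)\Big(\prod_{e=0}^{u-1}\binom{1/2}e+\text{terms vanishing at }Q\Big).$$
Hence $\Delta\ne0$, and the effective divisor $\operatorname{div}\Delta+uD$ has multiplicity at least $u(u-1)$ at $Q$. Its degree is at most $2du$, so $u\le2d+1$.

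Thus at most $4d+3$ of the $a_i$ have a pole at any one point. Therefore $m\le\log_2(2d)+2d(4d+3)\le16d^2$. ∎

We use Broberg's theorem [Br], in the form given in [ELV, Theorem 2.6].

> Let $Z\subset\mathbb P^M_{\mathbb Q}$ be geometrically irreducible, of dimension $j\ge1$ and degree $d$. Its rational points of naive height at most $H$ lie on $O_{M,d}\big(H^{(j+2)/d^{1/j}}\big)$ divisors of $Z$, each defined over $\mathbb Q$ and of degree $O_{M,d}(1)$.

If a variety is irreducible over $\mathbb Q$ but not geometrically irreducible, its rational points lie on boundedly many subvarieties of smaller dimension and bounded degree [ELV, Lemma 2.4(c)].

Start with the components of $Y_m$, and apply these two statements repeatedly until only points remain. At each stage, discard the components that miss $U$. The dimension drops at every step, and all degrees stay bounded in terms of $m$. By Lemma 11, the number of points of $U(\mathbb Q)$ of naive height at most $H$ is $O_m(H^{\eta(m)})$, where
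$$\eta(m)=\sum_{j\ge1}(j+2)\,\max\big(2^{\binom j2-1},\ \sqrt m/4\big)^{-1/j}.$$
Each term tends to $0$ as $m\to\infty$. The $j$-th term is at most $(j+2)2^{1-(j-1)/2}$, which is summable. So $\eta(m)\to0$.

Choose $m$ with $3\eta(m)\le\varepsilon$, and put $C_\varepsilon=m+21$. Suppose that $0<|n|\le X$ and $M_2(n)>C_\varepsilon$. By (L1), there is a $D_2(n)$-tuple of size $m$ in $[1,X^3]$. It gives a point of $U(\mathbb Q)$ of naive height at most $2X^3$. So $n$ lies in one of $O_\varepsilon(X^\varepsilon)$ square classes. Each class contains one squarefree integer, and at most $\sqrt X$ integers of absolute value at most $X$. This proves Theorem 1. ∎
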